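# Tautological Classes of Complete Intersections in Flag Manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gromov–Witten classes of every complete intersection in every flag manifold $G/P$ are tautological, in all genera and for arbitrary insertions. The main tool is a theorem on general projective manifolds: whether the classes of $X$ are tautological depends only on the class of $X$ in the Grothendieck ring of varieties.

## 1. Introduction

Lian, Liu and Yau end *Mirror Principle III* [20] by asking what becomes of the mirror principle in higher genus. We take up that question here.

Let $X$ be a complex projective manifold, and $\beta\in H_2(X,\mathbb Z)/\mathrm{torsion}$. Pushing the virtual class forward to the moduli space of curves gives the Gromov–Witten classes
$$\Omega^X_{g,n,\beta}(v_1,\dots,v_n)=\rho_*\Big(\prod ev_i^*v_i\cap[\overline M_{g,n}(X,\beta)]^{vir}\Big)\in H^*(\overline M_{g,n}),\qquad v_i\in H^*(X).$$
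The tautological ring $RH^*(\overline M_{g,n})$ is spanned by the boundary strata decorated with $\psi$ and $\kappa$ classes. All its integrals are known, and in general it is a small part of the cohomology. We call $X$ *tautological* if all its Gromov–Witten classes lie in this ring.

A balloon manifold, such as a flag manifold, is tautological by localization [12]. In genus zero, localization also computes the ambient invariants of the zero locus $X$ of a convex bundle, because the virtual class of $X$ is an Euler class. This is the starting point of the mirror principle. In higher genus the Euler class formula fails, and there are correction terms which ambient localization does not compute [5][10]. Our problem is whether the answer still lies in the tautological ring. A conjecture of Levine and Pandharipande [19], strengthened in [1], predicts that every $X$ is tautological. We prove two results.

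> *Every smooth complete intersection in $G/P$ is tautological, for every semisimple group $G$ and every parabolic subgroup $P$* (Theorem 5.6).

> *If the class of a projective manifold $X$ in the Grothendieck ring is an integral combination of classes of tautological manifolds, then $X$ is tautological* (Theorem 3.5).

The first result includes primitive and odd insertions. For classical groups it extends to zero loci of many nonsplit bundles. In the second, the combination may have negative coefficients.

The conjecture was known for curves [15] and for complete intersections in projective space [1]. Maulik and Ranganathan [21] proved it for complete intersections in products of projective spaces, and in toric varieties when the Newton polytopes have regular unimodular triangulations. Their degeneration theorem is an essential input here.

In genus zero, the decomposition of quantum cohomology under blow-ups is due to Iritani [14]. The idea of counting its pieces additively is due to Katzarkov, Kontsevich, Pantev and Yu [16]. Our comparison of a manifold with its fixed locus follows [8][11]. Reading a degeneration through the classes of its strata comes from [9][22], and degenerating along Schubert varieties is the theme of [6].

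We do not obtain closed formulas, and we do not settle the conjecture for complete intersections in arbitrary balloon manifolds.

### 1.1. Outline

In section 2 we attach a *defect* to a cohomological field theory. It is the rank of what remains after splitting off the largest tautological summand.

In section 3 we prove that the defects of the fixed components of a $\mathbb C^\times$ action satisfy a linear identity, Theorem 3.4. The reason is that the Seidel element is invertible. The identity makes the defect additive on the Grothendieck ring.

In section 4 we combine this with [21] to get a criterion for a member of a pencil to be tautological.

In section 5 we degenerate one equation at a time to the boundary of a Schubert cell. The special fibers are not reduced, so cyclic covers appear. We control these covers when their degree is at most 3, and reduce the remaining cases to Grassmannians.

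## 2. Set-up

Basic references: for cohomological field theories and Givental's group, [23][25]; for toroidal modifications, [17]; for Schubert varieties, [4].

Manifolds need not be connected. Odd classes are allowed, with the usual sign rule. *General* means outside a countable union of proper closed subsets. We take $n\geq1$ throughout, since the classes with $n=0$ are recovered by the dilaton equation.

Being tautological is invariant under deformation, and is preserved by products [2]. We use the following theorem, with curve classes summed over torsion.

**Theorem 2.1** ([21], Theorem C). *Let a projective manifold be flat over a smooth projective curve, with all singular fibers reduced simple normal crossing divisors. If the closed strata of one singular fiber are tautological, so are the smooth fibers.*

### 2.1. The defect of a field theory

A *theory* $\Omega$ over a field $K\supset\mathbb C$ means a cohomological field theory with unit $\mathbf 1$ on a finite dimensional superspace $(V,\eta)$. The class $\Omega_{0,3}$ makes $V$ an algebra, and the degree zero part of $\Omega_{0,n}$ is $\eta(v_1\cdots v_n,\mathbf 1)$. A theory is *tautological* if its values lie in $RH^*\otimes K$. It *splits along* an idempotent $e$ if it is the direct sum of theories on $eV$ and $(1-e)V$.

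Take even power series
$$\mathsf L\in \mathrm{Hom}(V',V)[[z]],\qquad \mathsf E\in V^{\otimes2}[[z,w]],\qquad \mathsf T\in z^2V[[z]],$$
with $\mathsf E$ symmetric. Let $(\mathsf L,\mathsf E,\mathsf T)\Omega$ be the usual sum over stable graphs. It has $\Omega$ at the vertices, $\mathsf L(\psi)$ at the legs, $\mathsf E(\psi,\psi')$ at the edges, and $\mathsf T(\psi)$ at any number of extra points, which are then forgotten.

Givental's group consists of the even series $R=1+O(z)$ with $R(z)R^*(-z)=1$. It acts on theories by
$$R.\Omega=\Big(R^{-1},\ \frac{\eta^{-1}-R^{-1}(z)\eta^{-1}R^{-1}(w)^t}{z+w},\ z(1-R^{-1})\mathbf 1\Big)\Omega$$
(section 2 of [23]). This action preserves the algebra $V$ and the property of being tautological.

**Lemma 2.2.** *Suppose that $\Omega$ and $\Theta=(\mathsf L,\mathsf E,\mathsf T)\Omega$ are both theories, and that $\mathsf L(0)$ is invertible. After identifying $V'$ with $V$ by $\mathsf L(0)$, we have $\Theta=R.\Omega$ for some $R$.*

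Proof: Restrict $\Theta$ to a boundary divisor $\overline M_{0,a}\times\overline M_{0,b}$. By the splitting axiom for $\Omega$ and excess intersection, the node carries $\eta^{-1}-(\psi+\psi')\mathsf E$. By the splitting axiom for $\Theta$, it carries $\mathsf L(\psi)\eta'^{-1}\mathsf L(\psi')^t$.

The lowest degree term of the difference therefore vanishes when contracted with the degree zero parts of $\Omega$. For large $a,b$ the monomials $\psi^i\psi'^j$ of a given degree are independent, so the two bivectors are equal. Hence $R=\mathsf L^{-1}$ lies in Givental's group and $\mathsf E$ has the required form.

It follows that the theory $R^{-1}.\Theta$ equals $(1,0,\mathsf T')\Omega$ for some $\mathsf T'$. Suppose $\mathsf T'$ has leading term $vz^k$. Then the leading term of the difference from $\Omega_{0,n}$ is $\kappa_{k-1}\,\eta(v_1\cdots v_n,v)$. This contradicts the unit axiom, because $\kappa_{k-1}$ differs from its pullback by $\psi^{k-1}$, which is nonzero for large $n$. So $\mathsf T'=0$. □

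**Lemma 2.3.** *Suppose $\Omega=R.\Theta$, where $\Omega$ splits along $f$ and $\Theta$ splits along $e$. Then $R=R'R''$ in Givental's group, where $R'$ commutes with $f$ and $R''$ commutes with $e$.*

Proof: The idempotents cut $V$ into four orthogonal blocks. Call two blocks opposite if they are separated both by $e$ and by $f$. Write $R=1+R_kz^k+\cdots$.

Take $v,v'$ in opposite blocks, and let $1'$ be the unit of the block of $v'$. Both $\Omega_{0,n}$ and $\Theta_{0,n}$ vanish on $(v,v',1',\dots,1')$. In complex degree $k$, only the leg at the first point contributes to their difference, and it gives $-\psi_1^k\,\eta(R_kv,v')$. Taking $n\geq k+3$, we see that $R_k$ has no component between opposite blocks.

Thus $R_k=r'+r''$, where $r'$ commutes with $f$, $r''$ commutes with $e$, and $r'z^k$, $r''z^k$ lie in the Lie algebra of Givental's group. Write $R=\exp(r'z^k)\,\tilde R\,\exp(r''z^k)$. Then $\tilde R=1+O(z^{k+1})$ satisfies the same hypothesis, and we continue by induction. □

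**Definition 2.4.** *Let $K$ be algebraically closed. An idempotent $e$ is good for $\Omega$ if some $R.\Omega$ splits along $e$, with a tautological summand on $eV$.*

**Lemma 2.5.** *(i) There is a largest good idempotent $e_\Omega$.*

*(ii) We have $e_{\Omega_1\oplus\Omega_2}=e_{\Omega_1}+e_{\Omega_2}$.*

*(iii) The idempotent $e_\Omega$ is unchanged when $K$ is enlarged. If $\Omega$ is defined over a subfield containing $\mathbb C$, so is $e_\Omega$.*

Proof: Suppose $\Omega=\Omega_1\oplus\Omega_2$ splits along $f$, and $e$ is good. By Lemma 2.3, $R'^{-1}.\Omega=R''.\Theta$ splits along both idempotents, and its summand on $eV$ is tautological. So $ef$ is good for $\Omega_1$ and $e(1-f)$ is good for $\Omega_2$. Conversely, good idempotents of the two summands add up to a good idempotent.

In particular, if $e$ and $f$ are both good, so is $f+e(1-f)$. Since there are finitely many idempotents, this proves (i) and (ii).

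That $e$ is good means that countably many polynomial equations in the coefficients of $R$ have a solution. Since $K$ is uncountable and algebraically closed, the Nullstellensatz holds for such systems. So enlarging $K$ changes nothing. Finally, a field automorphism fixing $\Omega$ permutes the good idempotents, hence fixes the largest one. □

We define the *defect* of a theory to be $\delta(\Omega)=\dim\,(1-e_\Omega)V$, computed over an algebraic closure. This is the total dimension, not the superdimension. It vanishes exactly when $\Omega$ is tautological.

## 3. General Projective Manifolds

Let $X$ be a connected projective manifold.

*Notations:*

(i) Let $\tau$ and $c$ be formal points of $H^{ev}(X)$, and let $\pi$ forget the last $m$ points. Put
$$\Omega_{\tau}(v_1,\dots,v_n)=\sum_{\beta,m}\frac{Q^\beta}{m!}\,\pi_*\Omega^X_{g,n+m,\beta}(v_1,\dots,v_n,\tau,\dots,\tau),$$
$$\Omega_{\tau,c}(v_1,\dots,v_n)=\sum_{m}\frac1{m!}\,\pi_*\big(\psi_{n+1}\cdots\psi_{n+m}\,\Omega_\tau(v_1,\dots,v_n,c,\dots,c)\big).$$
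The comparison of $\psi$ classes under a forgetful map shows that $\Omega_{\tau,c}$ is a theory with unit $1-c$. Its product is $a\star b\star(1-c)^{-1}$, where $\star$ is the quantum product at $\tau$. The two products have the same ideals.

(ii) The variables of $\tau$ of degree at most 2 enter only through $Q^\beta e^{\tau\cdot\beta}$. By the dilaton equation and a dimension count, the coefficients of $\Omega_{\tau,c}$ lie in the domain
$$\Lambda_X=\Big\{\sum_{\beta\ \mathrm{effective}}Q^\beta e^{\tau\cdot\beta}f_\beta\ \Big|\ f_\beta\in\mathbb C[\tau,c,(1-c_0)^{-1}]\Big\},$$
where $c_0$ is the component of $c$ in $H^0(X)$.

(iii) Let $W$ be a connected projective manifold with a $\mathbb C^\times$ action, and let $\lambda$ be the equivariant parameter. For a fixed component $F$, let $N_F$ be the normal bundle and $w_F$ the sum of its weights. We fix an equivariant ample class $\xi$, and assume that its weights on distinct fixed components are distinct.

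(iv) Let $\Omega^W$ be the equivariant version of $\Omega_{\tau,c}$, with $Q^\beta$ replaced by $q^{\xi\cdot\beta}$. Here $\tau$ and $c$ are written in a $\mathbb C[\lambda]$ basis of the even equivariant cohomology. This theory is defined over the first of the two normal domains
$$\mathcal R_0=\mathbb C[\lambda][[q,\tau,c]]\subset\mathcal R=\mathbb C((\lambda^{-1}))[[q,\tau,c]].$$
Let $\mathfrak m=(q,\tau,c)$. Over $\mathcal R$, the state space $V$ of $\Omega^W$ is a direct sum of ideals $V_F$ which reduce to $H^*(F)$ modulo $\mathfrak m$.

**Definition 3.1.** *The defect $\delta(X)$ is the defect of $\Omega_{\tau,c}$ over the fraction field of $\Lambda_X$. For disconnected $X$ we add over the components.*

Thus $\delta(X)\geq0$, with equality exactly when $X$ is tautological.

### 3.1. Localization in all genera

**Lemma 3.2.** *Over $\mathcal R$ we have $\Omega^W=R.\bigoplus_F\Theta^F$, where $\Theta^F$ is a theory on $V_F$ of defect $\delta(F)$.*

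Proof: We follow the argument of [11] and section 3 of [8], keeping classes instead of integrals. Call an element of $\mathcal R$ *small* if modulo $\mathfrak m$ it lies in $\lambda^{-1}\mathbb C[[\lambda^{-1}]]$. Power series in small elements converge coefficientwise. We first put $c=0$.

A fixed stable map consists of vertices, which are stable maps to the $F$, and of chains of rational curves moved by $\mathbb C^\times$. A chain has positive degree. Each of its two ends is free, marked, or attached to a vertex. The contributions to the localization formula [12] factor over these pieces, apart from the node smoothing terms. These have nonzero weight, so we may expand them in the cotangent classes of the vertices.

After integrating over the chains, $\Omega^W$ becomes a sum over graphs. A vertex carries
$$[\overline M_{g,n}(F,\beta)]^{vir}\big/\,e(R\pi_*f^*N_F),$$
and the legs, edges and forgotten points carry fixed power series in cotangent classes.

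The inverse Euler class is a scalar times the exponential of a combination of the classes $\lambda^{-k}ch_k$, $k\geq1$. By Riemann–Roch, the scalar multiplies genus $g$ by $\epsilon_F^{g-1}$ and rescales $Q^\beta$, in both cases by monomials in $\lambda$. By Appendix 1 of [7], $ch_k$ is the sum of a term with one forgotten point, terms at the marked points, and a term at the nodes. As in [7], the exponential is therefore a graph sum of the same kind. So we may remove it at the cost of small changes to the three series.

Next we absorb into these series all genus zero vertices that stabilization contracts. Let $t(z)$ be the resulting series at a forgotten point on $F$. For small $u\in H^{ev}(F)\otimes\mathcal R$, write $t=u+(t-u)$, and forget first the points carrying $u$.

The comparison of cotangent classes [18] replaces each remaining insertion $x(z)$ by $[S_u(z)x(z)]_+$, now evaluated on the cotangent class of the moduli of curves. Here $S_u$ is the genus zero two point operator of $F$, and $S_u-1$ is small. Hence there is a small $u=u_F$ for which $[S_u(t-u)]_+$ is divisible by $z$.

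Now restore $c$. This adds $z\mathsf L(z)c$ to the series at the forgotten points, where $\mathsf L$ is the series at the legs. No unstable vertices arise, since a product of $m$ cotangent classes vanishes on $\overline M_{0,m+1}$ and on $\overline M_{0,m+2}$. Let $c_F$ be the coefficient of $z$ in the resulting series. We obtain
$$\Omega^W=(\mathsf L,\mathsf E,\mathsf T)\bigoplus_F\Theta^F,\qquad \Theta^F_{g,n}=\epsilon_F^{g-1}\,\Omega^F_{u_F,c_F},$$
with $\mathsf T=O(z^2)$ and $\mathsf L(0)$ invertible. Lemma 2.2 gives the required $R$.

The factor $\epsilon_F^{g-1}$ does not change the defect. By Lemma 2.5(iii), it remains to check that the substitution $\Lambda_F\to\mathcal R$ defining $\Theta^F$ is injective.

At $q=0$ there are no chains, so $(u_F,c_F)$ agrees with $(\tau|_F,c|_F)$ modulo $\lambda^{-1}$. Thus $\lambda^{-1},u_F,c_F$ are coordinates on $\mathbb C[[\lambda^{-1},\tau|_F,c|_F]]$. For a nonzero element of $\Lambda_F$, consider the terms with the least $\xi\cdot\beta$. They contribute a finite sum of the $e^{u_F\cdot\beta}f_\beta(u_F,c_F)$, times monomials in $\lambda$. This sum is nonzero, because distinct exponentials are independent over rational functions. □

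### 3.2. From the Seidel element to a balancing identity

**Lemma 3.3.** *There is an operator $S$ on $V$, defined over $\mathcal R_0$, with the following properties.*

*(i) It commutes with quantum multiplication by even classes.*

*(ii) For some $m$, the operator $q^mS^{-1}$ is defined over $\mathcal R_0$.*

*(iii) For some integer $\sigma_F$, the operator $q^{-\sigma_F}S$ on $V_F$ is defined over $\mathcal R$. Modulo $\mathfrak m$, its only eigenvalue is a nonzero constant times $\lambda^{w_F}$.*

Proof: We use the shift operator $\mathbb S$, which refines the Seidel element [24]. We need the following facts from Definition 3.13, Theorem 3.14 and Corollaries 3.15–3.16 of [13].

The operator $\mathbb S$ is a power series in $q,\tau$ with coefficients polynomial in $\lambda,z$, and it shifts $\lambda$ to $\lambda-z$. It commutes with the quantum connection. Its product with the shift operator of the inverse action is a power of $q$. Finally,
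$$M\,\mathbb S=\Big(\bigoplus_F q^{\sigma_F}\Delta_F(z)\,e^{-z\partial_\lambda}\Big)M.\tag{3.1}$$
Here $M\equiv1 \bmod\mathfrak m$ is the fundamental solution, whose coefficients are rational in $\lambda,z$. The class $\Delta_F(z)$ is regular at $z=0$, and $\Delta_F(0)=\prod(x+w\lambda)^w$, the product running over the Chern roots $x$ of $N_F$ with their weights $w$.

Put $S=\mathbb S|_{z=0}$. Then (i) and (ii) are immediate.

Let $p_F$ be the classical projection onto $H^*(F)$, and put $P=M^{-1}p_FM$. The divisor equation reads $zq\partial_qM=M(\xi\star)-\xi M$. Therefore
$$P^2=P,\qquad zq\partial_qP=[P,\xi\star].$$

We claim that each coefficient of $P$ in $q,\tau$ is regular at $z=0$. Assume this for the coefficients of lower order. The first equation shows that the diagonal blocks of the next coefficient, with respect to $p_F$, are regular. The second shows that the off-diagonal blocks are regular, because $\mathrm{ad}\,\xi$ is invertible on them. This proves the claim.

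At $z=0$, the projector $P$ commutes with $\xi\star$ and reduces to $p_F$. So it is the projection onto $V_F$. By (3.1),
$$P\,\mathbb S=q^{\sigma_F}\big(\Delta_F(z)p_F+O(\mathfrak m)\big)e^{-z\partial_\lambda}.$$
The left side is regular at $z=0$. Setting $z=0$ gives (iii). □

**Theorem 3.4.** *We have $\sum_F w_F\,\delta(F)=0$.*

Proof: Let $V^{bad}=(1-e_{\Omega^W})V$. By Lemma 2.5(iii), this space is defined over the fraction field of $\mathcal R_0$. It is preserved by $S$. Let $D$ be the determinant of $S$ on it.

The element $D$ is integral over $\mathcal R_0$, so it lies in $\mathcal R_0$. By Lemma 3.3(ii), it divides a power of $q$. Hence $D$ is a power of $q$ times a unit of $\mathcal R_0$. Modulo $\mathfrak m$, such a unit is a constant independent of $\lambda$.

On the other hand, Lemmas 2.5 and 3.2 show that over the fraction field of $\mathcal R$, the space $V^{bad}$ is a direct sum of $S$-invariant subspaces of the $V_F$, of dimensions $\delta(F)$. On each, the characteristic polynomial of $q^{-\sigma_F}S$ divides the one on $V_F$, and so has coefficients in $\mathcal R$. By Lemma 3.3(iii),
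$$D=q^{\sum\sigma_F\delta(F)}\big(\mathrm{const}\cdot\lambda^{\sum w_F\delta(F)}+O(\mathfrak m)\big),\qquad\mathrm{const}\neq0.$$
Comparing the two descriptions proves the theorem. □

### 3.3. From the balancing identity to the Grothendieck ring

Let $\mathcal K=K_0(\mathrm{Var}_{\mathbb C})/([\mathbb A^1]-1)$. Let $\mathcal G\subset\mathcal K$ be the subgroup generated by the tautological manifolds. It is a subring, by [2].

**Theorem 3.5.** *The defect extends to an additive map $\mathcal K\to\mathbb Z$. Consequently, a projective manifold is tautological if and only if its class lies in $\mathcal G$.*

Proof: Let $Z\subset X$ be connected projective manifolds, with normal bundle $N$ of rank $r\geq1$. Let $\tilde X$ be the blow-up.

Apply Theorem 3.4 to $W=\mathbb P(N\oplus\mathcal O)$. The fixed components are $Z$ and $\mathbb P(N)$, with $w_F=r$ and $-1$. So
$$\delta(\mathbb P(N))=r\,\delta(Z).$$

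Apply it next to the blow-up of $X\times\mathbb P^1$ along $Z\times0$. The fixed components are $\tilde X$, $Z$ and $X$, with $w_F=1$, $1-r$ and $-1$. So
$$\delta(\tilde X)=\delta(X)+(r-1)\,\delta(Z).$$
In both cases any two fixed components are joined by an orbit, so $\xi$ has distinct weights on them.

Thus $\delta(\tilde X)-\delta(\mathbb P(N))=\delta(X)-\delta(Z)$. By Bittner's theorem [3], projective manifolds and these relations present $K_0(\mathrm{Var}_{\mathbb C})$. Since also $\delta(Z\times\mathbb P^1)=2\delta(Z)$, the defect descends to $\mathcal K$. It vanishes on $\mathcal G$. □

We will often use the following fact. If a torus acts on any variety $A$, then $[A]$ equals the class of the fixed locus in $\mathcal K$. Indeed, the complement of the fixed locus is a disjoint union of varieties of the form $\mathbb C^\times\times A'$.

**Corollary 3.6.** *A projective manifold with a torus action is tautological if and only if its fixed locus is. A blow-up along a submanifold of codimension at least two is tautological if and only if the base and the center are. A projective manifold stratified by products of affine spaces and tori is tautological.*

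## 4. Pencils

Let $M$ be a projective manifold, and $\sum_{i=1}^m E_i$ a simple normal crossing divisor with open strata $E_I^\circ$. Let $t$ be a rational function with divisor $\sum n_iE_i$. Put $n_I=\gcd_{i\in I}n_i$, with $n_\emptyset=0$.

If $n_I\neq0$, let $\tilde E_I^\circ\to E_I^\circ$ be the étale cover of [9]. In terms of local equations $x_i$ of the $E_i$, it is
$$y^{n_I}=t\Big/\prod_{i\in I}x_i^{n_i}.$$

**Lemma 4.1.** *Suppose that $1$ is a regular value of $t$ on each $E_I^\circ$ with $n_I=0$. Suppose also that $[\tilde E_I^\circ]\in\mathcal G$ whenever $n_i>0$ for some $i\in I$. Then $[E_\emptyset^\circ\cap\{t=1\}]\in\mathcal G$.*

Proof: Let $N$ be divisible by all nonzero $n_i$, and let $M'$ be the normalization of $M$ in the cover $\theta^N=t$. It is toroidal. When $n_I\neq0$, its stratum over $E_I^\circ$ is $\tilde E_I^\circ$.

By [17], for suitable $N$ there is a subdivision of the orthant $\mathbb R^m_{\geq0}$ giving a projective modification $M''\to M'$ with three properties: $M''$ is smooth, $\theta:M''\to\mathbb P^1$ is a morphism, and $\theta^{-1}(0)$ is reduced with simple normal crossings. Each stratum of $M''$ is a Zariski locally trivial torus bundle over a stratum of $M'$.

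The strata inside $\theta^{-1}(0)$ lie over those $\tilde E_I^\circ$ with some $n_i>0$. So the closed strata of this fiber have classes in $\mathcal G$, and are tautological by Theorem 3.5. Make the other singular fibers semistable by a base change unramified over $0$ and $1$. Theorem 2.1, applied after Stein factorization, shows that the smooth fiber $\theta^{-1}(1)$ is tautological.

This fiber is the union of $E_\emptyset^\circ\cap\{t=1\}$ and of torus bundles over two kinds of varieties. The first kind are the $\tilde E_I^\circ$ for which the $n_i$ take both signs. They lie in $\mathcal G$ by hypothesis. The second kind are the $E_I^\circ\cap\{t=1\}$ with $I\neq\emptyset$ and $n_I=0$. They lie in $\mathcal G$ by induction on dimension, applied to the closure of $E_I^\circ$. □

**Corollary 4.2.** *Let $\Lambda_1,\dots,\Lambda_m$ be base point free linear systems on a tautological manifold. Suppose that all complete intersections of general members of these systems are tautological. Then the same holds when products of the $\Lambda_i$ are allowed.*

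Proof: We use induction on the dimension of the complete intersection, and then on the total number of factors. Suppose one equation lies in a product $\Lambda\Lambda'$, and let $M$ be cut out by the other equations.

Take general $s\in\Lambda\Lambda'$, $s'\in\Lambda$, $s''\in\Lambda'$, and apply Lemma 4.1 to $t=s's''/s$. All the covers are trivial, and the closed strata inside $s's''=0$ are tautological by induction. So $\{s=s's''\}$ has class in $\mathcal G$. It is a general member of $\Lambda\Lambda'$. □

In particular, smooth hypersurfaces in projective space are tautological, as was shown in [1].

### 4.1. Twisting by a double cover

**Lemma 4.3.** *Let $\mathcal N$ be a line bundle on a projective manifold $M$. Let $a\in H^0(\mathcal N^2)$ have a reduced simple normal crossing divisor $B$. Suppose that the strata of $(M,B)$ and the double cover $\{ay^2=1\}\subset\mathcal N^{-1}$ have classes in $\mathcal G$. Then so does*
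$$\Phi=\{(y,z)\in\mathcal N^{-1}\times\mathbb A^k\ |\ ay^2=z_1^3+\cdots+z_k^3-1\neq0\}.$$

Proof: Let $\Pi$ be a smooth projective toroidal modification of $\mathbb P(\mathcal N^{-1}\oplus\mathcal O)$ on which $\sigma=ay^2$ is a morphism to $\mathbb P^1$. Scaling $y$ acts on $\Pi$, and $\sigma$ has weight 2.

The varieties $\Pi$, $\sigma^{-1}(0)$ and $\sigma^{-1}(\infty)$ are unions of torus bundles over strata of $M$, so they lie in $\mathcal G$. On the remaining strata over $B$, the function $\sigma$ is a primitive monomial along the torus fibers, because $B$ is reduced. So this part of $\Pi$ is piecewise a product with $\mathbb C^\times$, on which $\sigma$ is the projection, and the other factor has class in $\mathcal G$. Together with the hypothesis on the double cover, this gives $[\sigma^{-1}(1)]\in\mathcal G$.

Form the $\Pi$ bundle
$$Y=\big(\Pi\times(\mathbb C^{k+1}\setminus0)\big)/\mathbb C^\times\to\mathbb P^k.$$
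Let $\Lambda_1$ be the system of linear forms in $z_0,\dots,z_k$. Let $\Lambda_2$ be spanned by $\sigma$ and the quadratic forms. Both are base point free. We claim that their general complete intersections are tautological.

If no member of $\Lambda_2$ is used, we have a $\Pi$ bundle over a linear space. Otherwise we have an intersection of $Y'=\{\sigma=Q(z)\}$ with general hyperplanes and quadrics in $z$. By Corollary 4.2 it suffices to treat hyperplanes, that is, to treat $Y'$ with a smaller $k$. A maximal torus of $SO(Q)$ acts on $Y'$ and has isolated fixed points on $\mathbb P^k$. So $[Y']$ is a sum of copies of $[\sigma^{-1}(0)]$ and $[\sigma^{-1}(1)]$. This proves the claim.

The hypersurface
$$\sigma z_0=z_1^3+\cdots+z_k^3-z_0^3$$
is a smooth member of $\Lambda_1\Lambda_2$, as one sees by differentiating in $z$. By Corollary 4.2 and deformation invariance, it is tautological.

It is the union of $\Phi$ and three other parts: the locus $z_0=0$, the locus $z_0\neq0=\sigma$, and the rest of the locus over $B$. By the descriptions above, each of these has class in $\mathcal G$. □

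## 5. Flag Manifolds

Let $G$ be semisimple and simply connected, with $T\subset B\subset P$ as usual. The *height* of a dominant weight $\omega$ is the maximum of $\langle\omega,\alpha^\vee\rangle$ over all roots $\alpha$.

*Notations:*

(i) For a fixed point $v\in(G/P)^T$, let $C_v=Bv$. Let $\pi:Z_v\to\overline C_v$ be a Bott–Samelson resolution. It is $B$-equivariant and has finitely many $T$-fixed points. The complement of $C_v$ is a simple normal crossing divisor $\sum D_i$, which maps to smaller cells. We write $D_I^\circ$ for the open strata.

(ii) Let $Y\to G/P$ be a morphism from a projective manifold, composed with a general element of $G$. For $A\to G/P$, let $Y_A$ be the fiber product, and put $Y_v=Y_{C_v}$. By Kleiman transversality, $Y_{Z_v}$ is smooth with simple normal crossing boundary.

(iii) Let $L_\omega$ be a globally generated line bundle on $G/P$, and $s$ a general section with divisor $H$. Let $s_v$ be the extremal weight section that does not vanish at $v$. On $\overline C_v$ it is $B$-semiinvariant, and on $Z_v$ it has divisor $\sum m_iD_i$. Put $a_v=s/s_v$, a regular function on $Y_v$.

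(iv) Suppose $N$ divides $m_i$ for all $i\in I$. The $N$th roots of the leading coefficient of $s_v/s$ form a $\mu_N$ torsor on $Y_{D_I^\circ}\setminus H$. For a quasiprojective $\mu_N$ variety $\Gamma$, let $\Gamma_I$ be the associated bundle. Let $\Gamma(u)$ be the bundle on $Y_u\setminus H$ associated with the torsor $a_uy^N=1$.

**Lemma 5.1.** *(i) If $\pi:A\to G/P$ is $B$-equivariant and $A^T$ is finite, then $[Y_A]=\sum_{f\in A^T}[Y_{\pi(f)}]$ in $\mathcal K$.*

*(ii) Likewise $[\Gamma_I]=\sum_{f}[\Gamma(\pi(f))]$, where $f$ runs over the fixed points of $D_I^\circ$.*

*(iii) If $D_I^\circ$ has a fixed point and $m_i>0$ for some $i\in I$, then $N$ is at most the height of $\omega$.*

Proof: A unipotent subgroup of $B$ acts simply transitively on $C_u$. It identifies $\pi^{-1}(C_u)$ with $C_u\times\pi^{-1}(u)$. Now let $T$ act on the second factor alone, and take fixed points. This proves (i).

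Over $C_u$, write $s_v/s=(s_v/s_u)/a_u$. The torsor defined by the first factor is equivariant for the unipotent group, so it is pulled back from the fiber over $u$. A finite cover of $T$ acts on it, because $s_v/s_u$ is semiinvariant. Taking fixed points again proves (ii).

For (iii), let $f$ be a fixed point over $u$. The leading coefficient of $s_v/s_u$ trivializes the $N$th power of the fiber of $\mathcal O(-\sum_I m_iD_i/N)$ at $f$. Hence
$$v\omega-u\omega=N\gamma$$
for some $\gamma$ in the root lattice. Since $s_v(u)=0$, we have $\gamma\neq0$. A nonzero element of the root lattice is not minuscule, so $\langle\gamma,\alpha^\vee\rangle\geq2$ for some root $\alpha$. The left side pairs with $\alpha^\vee$ to at most twice the height. □

**Definition 5.2.** *We call $Y\to G/P$ cellular if $[Y_v]\in\mathcal G$ for all $v$.*

By Lemma 5.1(i), the classes $[Y_{Z_v}]$ and $[Y_v]$ are related by a unitriangular matrix. So $Y$ is cellular exactly when all the $Y_{Z_v}$ are tautological. Any other $B$-equivariant resolutions with finitely many fixed points would serve as well.

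A cellular $Y$ is tautological, and $G/P$ is cellular over itself. For $P'\subset P$, the manifold $Y$ is cellular over $G/P$ exactly when its pullback is cellular over $G/P'$.

### 5.1. Weights of small height

**Theorem 5.3.** *If $Y$ is cellular and $\omega$ has height at most $3$, then $Y\cap H$ is cellular.*

Proof: Let $h=z_1^d+\cdots+z_k^d$, with $d\in\{2,3\}$ and $k\geq0$. We prove
$$[\{(x,z)\in Y_v\times\mathbb A^k\ |\ a_v(x)=h(z)\}]\in\mathcal G.\tag{5.1}$$
The case $k=0$ is the theorem. We use induction on $\dim C_v$, and for each $v$ we treat $k=0$ first.

Apply Lemma 4.1 to
$$M=\mathbb P^k\times Y_{Z_v},\qquad t=(h-1)\,s_v/s.$$
The boundary consists of the closure of $\{h=1\}$, the hyperplane at infinity, the $D_i$, and $H$. The orders of $t$ along them are $1$, $-d$, $m_i$ and $-1$. For $k=0$ the first two are absent. The value $1$ is regular, since we are free to scale $s$.

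The locus $t=1$ in the open stratum is $\{h=1+a_v\}$ with $\{h=1\}\times\{a_v=0\}$ removed. The removed part is empty for $k=0$, and lies in $\mathcal G$ once that case is known. Since $s_v+s$ is a general section, the conclusion of Lemma 4.1 gives (5.1). We check its hypothesis.

On a stratum inside $H$ or inside the closure of $\{h=1\}$, the cover is trivial. Such a stratum is a product. The factor in $\mathbb P^k$ lies in $\mathcal G$ by Corollary 4.2. By Lemma 5.1(i), the other factor is a combination of the classes $[Y_u]$ and $[Y_u\cap H]$. Among the strata we must consider, $u=v$ occurs only inside the closure of $\{h=1\}$, hence only for $k\geq1$. So all these strata lie in $\mathcal G$.

Every other stratum we must consider lies over some $D_I^\circ$ with a positive $m_i$. By Lemma 5.1(ii)–(iii), it suffices to treat covers over $Y_u\setminus H$, where $C_u$ is a smaller cell and $N=\gcd_I m_i\leq3$.

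Over the hyperplane at infinity the cover has degree $\gcd(N,d)$. It is either trivial or equal to $\{a_u=h(z)\neq0\}$, so it lies in $\mathcal G$.

Over $\mathbb A^k$ the cover is
$$\{(x,y,z)\ |\ a_u(x)\,y^N=h(z)-1\neq0\}.\tag{5.2}$$
If $N=1$ this is a product. If $k=0$ it is $\{a_u=-y^{-N}\}$, which is handled by (5.1) in one variable. Three cases remain.

*Case $N=d$.* Divide by $y^d$ and put $z'=z/y$, $w=1/y$. The equation becomes $a_u=h(z')-w^d$, with $w\neq0$ and $a_u\neq0$. This is handled by (5.1) in $k+1$, $k$ and $0$ variables.

*Case $d=2$, $N=3$.* Taking fixed points of a maximal torus of $SO(k)$, we may assume $k\le1$. For $k=1$, put $x_1=(z-1)/y$ and $x_2=(z+1)/y$. This identifies (5.2) with
$$x_1x_2(x_2-x_1)=2a_u\neq0.$$
A binary cubic with distinct roots is a sum of two cubes, so (5.1) applies.

*Case $d=3$, $N=2$.* Here (5.2) is $\Gamma(u)$ for $\Gamma=\{y^2=h-1\neq0\}$. Let $D_i$ and $m_i$ now refer to $Z_u$. Apply Lemma 4.3 on $Y_{Z_u}$, with $a=s/s_u$ and $\mathcal N=\mathcal O(\sum\lceil m_i/2\rceil D_i)$. Its hypotheses follow from Lemma 5.1(i)–(ii) and from (5.1) for the cells in $\overline C_u$.

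By Lemma 5.1(ii), $[\Phi]$ is $[\Gamma(u)]$ plus a sum of classes $[\Gamma(u')]$ for smaller cells. So $[\Gamma(u)]\in\mathcal G$ by induction on $u$. □

**Corollary 5.4.** *Let $p:G/P'\to G/P$ be a projective bundle with $\mathcal O(1)=L_\mu$, where $\mu$ is a sum of fundamental weights of height at most $3$. If $Y\to G/P$ is cellular, so is the zero locus $X\subset Y$ of a general section of $p_*L_\mu$.*

Proof: The pullback $Y'$ of $Y$ is cellular. By Theorem 5.3, so are its general complete intersections for the fundamental weights in $\mu$. Corollary 4.2, applied to each $Y'_{Z_v}$, then shows that a general divisor $H\subset Y'$ of $L_\mu$ is cellular.

Let $r$ be the rank of $p_*L_\mu$. The fibers of $H\to Y$ are $\mathbb P^{r-1}$ over $X$, and $\mathbb P^{r-2}$ elsewhere. So the part of $H$ over $C_v$ has class $(r-1)[Y_v]+[X_v]$. This class lies in $\mathcal G$, because $p^{-1}(C_v)$ is a union of cells. □

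### 5.2. Weights of large height

Call simple roots $\alpha_1,\dots,\alpha_k$, with fundamental weights $\omega_1,\dots,\omega_k$, an *arm* if
$$\alpha_i=2\omega_i-\omega_{i-1}-\omega_{i+1}\quad(1\le i<k),\qquad\omega_0=0.$$
Let $P_i$ be the parabolic subgroup whose Levi factor has simple roots $\alpha_1,\dots,\alpha_{i-1}$. Thus $P_1=B$.

Let $\mathbb V$ be the representation with highest weight $\omega_1$. Its weight lines of weights $\omega_j-\omega_{j-1}$, $j\leq i$, span a $P_i$-stable subspace. This gives a subbundle $S_i\subset\mathbb V\otimes\mathcal O$ on $G/P_i$, with $\det S_i^*=L_{\omega_i}$. The map $G/B\to G/P_k$ is the complete flag bundle of $S_k$. Each $\mathbb P(S_i)$ is a flag manifold of $G$, with $\mathcal O(1)=L_{\omega_1}$.

**Lemma 5.5.** *Suppose $\omega_1$ has height at most $3$, and $Y\to G/P_k$ is cellular. Then $Y\cap H$ is cellular for a general divisor $H$ of $L_{\omega_k}$.*

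Proof: The bundle $S_k$ maps $G/P_k$ to the Grassmannian $Gr=Gr(k,\mathbb V)$. Since $H^0(L_{\omega_k})$ is irreducible, $H$ is the pullback of a general Plücker hyperplane. The Plücker weight has height 1. By Theorem 5.3 for the group $SL(\mathbb V)$, it suffices to show that each $Y_{Z_v}$ is cellular over $Gr$.

Take a general flag $F_\bullet$ in $\mathbb V$. The Schubert varieties of $Gr$ have the equivariant resolutions
$$K_b=\{S_1\subset\dots\subset S_k\ |\ S_i\subset F_{b_i}\},\qquad b_1<\dots<b_k,$$
which have finitely many fixed points. The manifold $Y\times_{Gr}K_b$ is cut out of $Y\times_{G/P_k}G/B$ by independent general sections of the bundles $S_i^*$.

Impose these sections in the order $i=k,k-1,\dots,1$. At stage $i$ the earlier conditions are defined over $G/P_i$, so Corollary 5.4 applies. Hence $Y\times_{Gr}K_b$ is cellular over $G/B$, and therefore over $G/P_k$. By Lemma 5.1(i), $[Y_{Z_v}\times_{Gr}K_b]\in\mathcal G$ for all $v$ and $b$, as required. □

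**Theorem 5.6.** *(i) For any semisimple $G$ and any parabolic $P$, every smooth complete intersection in $G/P$ is tautological.*

*(ii) Suppose $G$ has no factor of type $F_4$, $E_7$ or $E_8$. Let $\mathcal V$ be a direct sum of bundles $p_*L_\mu$, where $\mu$ is dominant and $p:G/P'\to G/P$ is a projective bundle with $\mathcal O(1)=L_\mu$. Then the zero locus of any transverse section of $\mathcal V$ is tautological.*

Proof: By deformation invariance we may take the sections to be general.

The heights of the fundamental weights are the coefficients of the highest coroot. In Bourbaki's numbering, the table lists the nodes of height greater than 3, each with an arm that ends at it.

| Type | Nodes | Arms |
|---|---|---|
| $F_4$ | 2 | (1,2) |
| $E_7$ | 4 | (2,4) |
| $E_8$ | 4, 5, 6, 3 | (8,7,6,5,4), (8,7,6,5), (8,7,6), (1,3) |

Each arm starts at a node of height 2. Since no other type occurs, (ii) follows by repeated use of Corollary 5.4.

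For (i), pulling back to $G/B$ multiplies the class in $\mathcal K$, and hence the defect, by a positive integer. So we may take $P=B$. By Corollary 4.2 we may assume that every equation has a fundamental weight.

Start with the cellular manifold $G/B$. First impose the equations of height greater than 3, one simple factor at a time, in the order of the table. When we impose an equation at the end of an arm, no earlier equation belongs to a preceding node of that arm. So the manifold obtained so far is pulled back from $G/P_k$, and Lemma 5.5 applies.

Then impose the remaining equations using Theorem 5.3. The result is cellular, hence tautological. □

*Example.* On a Grassmannian with universal bundles $S$ and $Q$, part (ii) applies to all direct sums of the bundles $\mathcal O(j)$, $S^*(j)$, $Q(j)$, $S(j+1)$ and $Q^*(j+1)$, with $j\geq0$. Part (i) covers, for instance, all smooth linear sections of the spinor varieties, of the Cayley plane and of the Freudenthal variety. For all these manifolds, every Gromov–Witten class of odd degree vanishes.

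### 5.3. Other balloon manifolds

Sections 3 and 4 apply to any projective manifold. Section 5 uses two properties of flag manifolds. The resolutions are trivial over each cell, and the cyclic covers have bounded degree.

On a general toric manifold, Lemma 4.1 leads instead to abelian covers of projective space branched along hyperplanes. Some of these are rigid, and we do not know whether they are tautological. The cases of arbitrary balloon manifolds and of arbitrary homogeneous bundles remain open.
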